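\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{\LARGE Uniform multicommodity flows and concentration of measure in minor excluded directed graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} A directed graph excludes $K_h$ if $K_h$ is not a minor of its underlying undirected graph. We prove that the max-flow min-cut theorem of Klein, Plotkin and Rao holds for directed graphs. Our main results, for a directed graph excluding $K_h$, are: (1) the flow-cut gap for uniform demands, and more generally for product demands, is $O(\log h)$, with capacities on arcs or on vertices, and this is optimal; (2) the directed distance embeds into the line with average distortion $O(\log h)$; and (3) directed tree-width can be approximated within a factor $O(\log h)$ in polynomial time. The first result settles the uniform case of a question of Salmasi, Sidiropoulos and Sridhar. A bound independent of the number of vertices appears to be new even for planar directed graphs.

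\section{Introduction}

Let $G=(V,E)$ be a finite directed graph (a {\it digraph}) with capacities $c:E\to[0,\infty)$, and let $\mu$ be a probability measure on $V$ that is not a point mass. The {\it maximum concurrent flow} is the largest $\lambda$ for which one can send $\lambda\mu(x)\mu(y)$ units of flow from $x$ to $y$, for all ordered pairs $(x,y)$ at once, within the capacities. Such demands are called {\it product demands}, and {\it uniform demands} if $\mu$ is uniform. Writing $c(S,V\smallsetminus S)$ for the capacity of the arcs that leave $S$, we have
\[
\lambda\le\varphi:=\min_{0<\mu(S)<1}\frac{c(S,V\smallsetminus S)}{\mu(S)\,\mu(V\smallsetminus S)}.
\]
The ratio $\varphi/\lambda$ is the {\it flow-cut gap}. We say that $G$ {\it excludes} $K_h$ if its underlying undirected graph does not contain $h$ pairwise disjoint and pairwise adjacent connected sets of vertices ({\it branch sets}).

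Leighton and Rao \cite{LR99} proved that the gap is $O(\log n)$ for graphs and digraphs with $n$ vertices, and that expanders attain this bound. For undirected graphs excluding $K_h$, Klein, Plotkin and Rao \cite{KPR93} obtained the bound $O(h^3)$, which does not depend on $n$. It was lowered to $O(h^2)$ in \cite{FT03}, to $O(h)$ in \cite{AGGNT19}, and to the optimal $O(\log h)$ by Conroy and Filtser \cite{CF25}. Each of these results comes from a random partition into pieces of small diameter. Such partitions also give embeddings into the line with small average distortion \cite{Rab08}, and through them bounds for vertex capacities and approximations of tree-width \cite{FHL08}.

Much less is known for digraphs. Salmasi, Sidiropoulos and Sridhar \cite{SSS19} asked whether the flow-cut gap is bounded on every minor excluded family of digraphs. For uniform demands they proved this for series-parallel digraphs and for bounded path-width. Kawarabayashi and Sidiropoulos \cite{KS21} proved, for planar digraphs, the bounds $O(\log^2n)$ for uniform demands and $O(\log^3n)$ for arbitrary demands, and left the extension to excluded minors as an open problem. Chekuri and Jain \cite{CJ26} treated planar digraphs with vertex weights. For tree-width $t$ and arbitrary demands, An and Filtser \cite{AF26} obtained $O(t\log n)$, improving on \cite{MSS18}. As far as we know, the best bound for uniform demands on planar digraphs has remained the general bound $O(\log n)$ of \cite{LR99}. (In these papers any set of arcs may serve as a cut. The resulting minimum lies between $\lambda$ and $\varphi$, so our upper bounds apply to it too.)

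Our goal is to answer the question of \cite{SSS19} for uniform and product demands, which is the setting of the theorem of \cite{KPR93}. Arbitrary demands are not treated here. Our main results and observations are:

\begin{itemize}
\item A measure on a digraph excluding $K_h$ either lives mostly on a set of diameter $O(\Delta)$, or gives constant mass to two sets at directed distance $\Omega(\Delta/\log h)$ (Theorem \ref{T:Main}). Consequently the digraph embeds into the line with average distortion $O(\log h)$ (Theorem \ref{T:Line}).

\item The flow-cut gap for product demands on digraphs excluding $K_h$ is $O(\log h)$, for arc capacities and for vertex capacities (Theorem \ref{T:Flow}). This order is best possible.

\item On digraphs excluding $K_h$, directed tree-width has a polynomial-time $O(\log h)$-approximation (Theorem \ref{T:Dtw}).

\item The flow-cut bound cannot be obtained from random partitions, the tool of \cite{KPR93,KS21,SSS19}. Their directed analogue has unbounded loss already for tree-width $4$ (Example \ref{E:NoPart}).
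\end{itemize}

We start from the way in which Ostrovskii and Rosenthal \cite{OR15} used the method of \cite{KPR93} to bound the Assouad-Nagata dimension of minor excluded graphs. They cut the graph $h$ times, each time measuring distances in what the earlier cuts have left, and keep only the points far from every cut. Short paths ending at such points survive all of the cuts. This principle has a one-sided form that is valid in digraphs (Observation \ref{O:Survive}). We apply it to the bulk of a single measure, and never construct a partition of the whole digraph.

\section{Minor exclusion and concentration of measure}

Let $G=(V,E)$ be a digraph with lengths $\ell:E\to[0,\infty)$. Paths are directed and may consist of one vertex. A {\it $t$-path} is a path of length at most $t$. The words {\it connected}, {\it component} and {\it adjacent} refer to the underlying undirected graph, unless preceded by ``strong'' or ``strongly''. For a subgraph $H$, let $d_H(A,B)$ be the least length of a path in $H$ from $A$ to $B$, or $\infty$ if there is none. Put
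\[
B^+_H(A,t)=\{v: d_H(A,v)\le t\},\qquad B^-_H(A,t)=\{v: d_H(v,A)\le t\}.
\]
We omit the subscript if $H=G$. Throughout the paper $h\ge3$ is an integer, and
\[
\delta=(4h)^{-3},\qquad m=\lceil\log_2(1/\delta)\rceil=O(\log h).
\]

\begin{theorem}\label{T:Main}
Let $G$ be a digraph with lengths that excludes $K_h$, let $\mu$ be a probability measure on $V$, and let $\Delta>0$. Then at least one of the following holds.
\begin{enumerate}
\item[(i)] There is a vertex $z$ with $\mu\big(B^+(z,\Delta)\cap B^-(z,\Delta)\big)\ge 2/3$.
\item[(ii)] There are sets $A,B\subset V$ with $\mu(A),\mu(B)\ge 1/16$ and $d(A,B)>\Delta/(6m)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The proof uses neither the graph minor structure theorem nor any partition theorem. Applied to digraphs with symmetric lengths, it gives a short proof of the undirected $O(\log h)$ flow-cut bound for product demands that follows from \cite{CF25}.
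\end{remark}

We need three lemmas. The first is the directed form of the repeated cutting in \cite{KPR93,OR15}.

\begin{lemma}\label{L:Minor}
Let $H$ be a digraph with lengths, $\nu$ a finite measure on $V(H)$, and $r>0$. Assume that
\begin{enumerate}
\item[(a)] $d_H(A,B)\le r$ whenever $\nu(A),\nu(B)\ge\delta$;
\item[(b)] $\nu\big(B^+_H(z,2(h+1)r)\big)<\delta$ for every vertex $z$;
\item[(c)] $\nu(V(H))\ge(h^2+2h)\delta$.
\end{enumerate}
Then $H$ does not exclude $K_h$.
\end{lemma}

\begin{proof}
Let $H_0=H$. For $i=1,\dots,h$ we shall choose a connected set $X_i$ in $H_{i-1}$ such that
\begin{equation}\label{E:N}
N_i:=B^+_{H_{i-1}}(X_i,ir)\quad\text{satisfies}\quad\delta\le\nu(N_i)<2\delta,
\end{equation}
and then put $H_i=H_{i-1}-X_i$. Note that $X_i\subset N_i$. Only $X_i$ is deleted; the rest of $N_i$ stays available for paths.

\begin{observation}\label{O:Survive}
Suppose that $X_1,\dots,X_k$ have been chosen and $0\le i\le k$. An $(i+1)r$-path of $H_i$ whose last vertex is outside $N_{i+1}\cup\dots\cup N_k$ is contained in $H_k$.
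\end{observation}

Indeed, otherwise let $j>i$ be the least index for which the path meets $X_j$. The path lies in $H_{j-1}$ and has length at most $jr$, so its last vertex is in $N_j$, a contradiction.

Suppose that $X_1,\dots,X_{i-1}$ have been chosen, and let
\[
U_i=V(H)\smallsetminus(N_1\cup\dots\cup N_{i-1})\subset V(H_{i-1}).
\]
By (c) and \eqref{E:N}, $\nu(U_i)\ge3\delta$. By Observation \ref{O:Survive},
\begin{equation}\label{E:Stay}
\text{every $r$-path of $H$ ending in $U_i$ lies in $H_{i-1}$.}
\end{equation}
Some component of $H_{i-1}$ has measure at least $\delta$. If not, there is a union of components whose intersection $A$ with $U_i$ satisfies $\delta\le\nu(A)<2\delta$. Then (a) gives an $r$-path from $A$ to $U_i\smallsetminus A$, contrary to \eqref{E:Stay}.

Order the vertices of such a component so that every initial segment is connected. Let $X_i$ be the shortest initial segment for which $\nu(N_i)\ge\delta$. By (b), adding one vertex to a segment increases the measure of its ball by less than $\delta$. Hence \eqref{E:N} holds, and the construction is complete.

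Next, let
\[
M_i=U_i\smallsetminus B^+_{H_{i-1}}(X_i,(i+1)r).
\]
By \eqref{E:Stay} there is no $r$-path in $H$ from $N_i$ to $M_i$, so (a) gives $\nu(M_i)<\delta$. Therefore the set $\Omega=V(H)\smallsetminus\bigcup_{i=1}^h(N_i\cup M_i)$ satisfies
\[
\nu(\Omega)>(h^2+2h)\delta-3h\delta=h(h-1)\delta .
\]

Fix $x\in\Omega$. For each $i$ there is an $(i+1)r$-path in $H_{i-1}$ from $X_i$ to $x$. Let $Q_i(x)$ be the part of this path that follows its last vertex in $X_i$. It is nonempty because $x\notin X_i$. It lies in $H_i$, and hence in $H_h$ by Observation \ref{O:Survive}. Thus $T(x)=\bigcup_{i=1}^hV(Q_i(x))$ is a connected set that is disjoint from, and adjacent to, each of $X_1,\dots,X_h$.

If $x'\in\Omega$ and $T(x')$ meets $Q_i(x)$, then the distance from the first vertex of $Q_i(x)$ to $x'$ is at most $2(h+1)r$. By (b), the set of $x'\in\Omega$ for which $T(x')$ meets $T(x)$ has measure less than $h\delta$. So we can choose $x_1,\dots,x_h\in\Omega$ one after another with $T(x_1),\dots,T(x_h)$ pairwise disjoint. The sets $X_i\cup T(x_i)$, $1\le i\le h$, are the branch sets of a $K_h$-minor.
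\end{proof}

The radius in (b) exceeds $r$ by a factor of order $h$. The next lemma keeps this factor out of the final estimate: balls of any given radius can be made light by deleting a few paths. Its proof adapts the procedure of adding and discarding branch sets due to Alon, Seymour and Thomas \cite{AST90} and Plotkin, Rao and Smith \cite{PRS94}.

\begin{lemma}\label{L:Light}
Let $G$ and $\mu$ be as in Theorem \ref{T:Main}, and let $\rho>0$. There is a set $Y\subset V$, which is the union of the vertex sets of at most $3h^2$ $\rho$-paths, such that $\mu\big(B^+_{G-Y}(z,\rho)\big)\le1/2$ for every $z\in V\smallsetminus Y$.
\end{lemma}

\begin{proof}
For $Y\subset V$ let
\[
Z(Y)=\big\{z\in V\smallsetminus Y:\mu\big(B^+_{G-Y}(z,\rho)\big)>1/2\big\}.
\]
Enlarging $Y$ can only shrink $Z(Y)$. By a {\it model} we mean a family of pairwise disjoint, pairwise adjacent connected sets, each of which is the union of at most $3h$ $\rho$-paths. A model has at most $h-1$ members, and the empty family is a model. It suffices to show that if $Y$ is the union of a model and $z\in Z(Y)$, then there is a model whose union $Y''$ satisfies $Z(Y'')\subset Z(Y)\smallsetminus\{z\}$.

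A {\it chain} is a walk in the underlying graph that starts at $z$ and is a concatenation of at most three $\rho$-paths, each traversed forwards or backwards. An initial part of a chain is a chain. Call a member of the model {\it visible} if some chain ends in it and has no earlier vertex in $Y$. Let $Y'$ be the union of the visible members. A chain that avoids $Y'$ also avoids $Y$, since its first vertex in $Y$ would belong to a visible member.

We claim that $Z(Y')\subset Z(Y)$. Let $z'\in Z(Y')$. The balls $B^+_{G-Y'}(z,\rho)$ and $B^+_{G-Y'}(z',\rho)$ have measure greater than $1/2$, so they share a vertex $w$. Let $Q$ be any $\rho$-path of $G-Y'$ starting at $z'$. Going forwards from $z$ to $w$, backwards from $w$ to $z'$, and then along $Q$, we get a chain that avoids $Y'$. Hence $Q$ avoids $Y$. Thus $z'\notin Y$ and $B^+_{G-Y}(z',\rho)=B^+_{G-Y'}(z',\rho)$, which proves the claim.

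For each visible member choose a chain witnessing its visibility, and delete the last vertex of that chain. Let $Y_0$ consist of $z$ and the vertices of the shortened chains. It is connected, disjoint from $Y$, and adjacent to every visible member. It is the union of at most $3(h-1)+1$ $\rho$-paths. So $Y_0$ and the visible members form a model, and $Y''=Y'\cup Y_0$ has the required property.
\end{proof}

Together the two lemmas separate sets of polynomially small measure, with only a constant loss in distance. The use of the order along a path in the next proof is familiar from Thorup's work on planar digraphs \cite{Tho04}.

\begin{lemma}\label{L:Weak}
Let $G$ and $\mu$ be as in Theorem \ref{T:Main}, and let $r>0$. Then at least one of the following holds.
\begin{enumerate}
\item[(1)] For some vertex $z$, both $B^+(z,3r)$ and $B^-(z,3r)$ have measure greater than $1-\delta$.
\item[(2)] There are sets $A,B$ with $\mu(A),\mu(B)\ge\delta$ and $d(A,B)>r$.
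\end{enumerate}
\end{lemma}

\begin{proof}
Assume that both fail. The distance from $B^+(z,2r)$ to the complement of $B^+(z,3r)$ exceeds $r$. Since (2) fails, $\mu(B^+(z,2r))\ge\delta$ implies $\mu(B^+(z,3r))>1-\delta$. The same holds for $B^-$. Since (1) fails,
\begin{equation}\label{E:OneSide}
\min\big\{\mu(B^+(z,2r)),\,\mu(B^-(z,2r))\big\}<\delta\quad\text{for every }z\in V.
\end{equation}

Take $Y$ from Lemma \ref{L:Light} with $\rho=(2h+3)r$. Group the vertices of a $\rho$-path according to which of the intervals $[0,r],(r,2r],\dots$ contains their distance along the path from its first vertex. This gives at most $2h+3\le3h$ $r$-paths. Hence $Y$ is the union of a family $\mathcal P$ of at most $9h^3$ $r$-paths.

Let $P=p_1\dots p_k$ belong to $\mathcal P$. Let $j\in\{0,\dots,k\}$ be the largest index for which
\[
D_P^-:=B^-(\{p_1,\dots,p_j\},r)
\]
has measure less than $\delta$, and put $D_P^+=B^+(\{p_{j+1},\dots,p_k\},r)$. We claim that $\mu(D_P^+)<\delta$. This is clear if $j=k$. If $j<k$, then $B^-(p_{j+1},2r)$ contains $B^-(\{p_1,\dots,p_{j+1}\},r)$, so it has measure at least $\delta$. As $D_P^+\subset B^+(p_{j+1},2r)$, the claim follows from \eqref{E:OneSide}.

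An $r$-path that meets $P$ either starts in $D_P^-$ or ends in $D_P^+$. Let
\[
U=V\smallsetminus\bigcup_{P\in\mathcal P}(D_P^-\cup D_P^+).
\]
Then $U\cap Y=\emptyset$, every $r$-path with both ends in $U$ avoids $Y$, and $\mu(U)\ge1-18h^3\delta>2/3$.

We check the assumptions of Lemma \ref{L:Minor} for $H=G-Y$ and $\nu(A)=\mu(A\cap U)$. If $\nu(A),\nu(B)\ge\delta$, then the failure of (2) gives an $r$-path from $A\cap U$ to $B\cap U$. This path lies in $H$, so (a) holds. If (b) failed at $z$, then (a) would give
\[
\mu\big(B^+_H(z,\rho)\big)\ge\nu\big(B^+_H(z,\rho)\big)>2/3-\delta>1/2,
\]
contrary to the choice of $Y$. Finally, (c) holds because $(h^2+2h)\delta<2/3$. So $H$ has a $K_h$-minor, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Main}]
We enlarge the sets given by Lemma \ref{L:Weak} by region growing, as in \cite{LR99}. Assume that (i) fails. Put $r=\Delta/3$ and $s=r/(2m)=\Delta/(6m)$. We maintain disjoint sets $L,U,R$ such that
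\begin{equation}\label{E:Inv}
d(L,U)>s,\qquad d(U,R)>s,\qquad \mu(L)+\mu(R)\ge\tfrac12\big(1-\mu(U)\big).
\end{equation}
Initially $U=V$ and $L=R=\emptyset$.

While $\mu(U)>3/4$, apply Lemma \ref{L:Weak} to the whole digraph $G$ and the measure $\mu_U(A)=\mu(A\cap U)/\mu(U)$. Alternative (1) would imply (i), since $\frac34(1-2\delta)\ge\frac23$. So there are $A,B$ with $\mu_U(A),\mu_U(B)\ge\delta$ and $d(A,B)>2ms$. The balls $B^+(A,ms)$ and $B^-(B,ms)$ are disjoint, so one of them has $\mu_U$-measure at most $1/2$.

Suppose it is the first, and let $a_j=\mu_U(B^+(A,js))$. Since $a_m<1\le2^ma_0$, there is a $j<m$ with $a_{j+1}\le2a_j$. Add $U\cap B^+(A,js)$ to $L$, and remove $B^+(A,(j+1)s)$ from $U$. If it is the second ball, do the same with the balls $B^-(B,js)$ and with $R$ in place of $L$. In both cases \eqref{E:Inv} is preserved, and $U$ loses at least one vertex and at most half of its measure.

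When the process stops, $3/8<\mu(U)\le3/4$. By \eqref{E:Inv}, one of $L$ and $R$ has measure at least $1/16$. Thus one of the pairs $(L,U)$ and $(U,R)$ satisfies (ii).
\end{proof}

\begin{remark}\label{R:Alg}
For rational data the proof finds the vertex in (i) or the sets in (ii) in deterministic polynomial time. We may assume $h\le|V|+2$. The construction in Lemma \ref{L:Light} and the loop above each take at most $|V|$ rounds, and visibility is decided by shortest path computations. In Lemma \ref{L:Weak}, including its use of Lemma \ref{L:Minor}, the failure of (2) is applied only to $O(|V|)$ explicitly constructed pairs of sets. We test (1) directly, and test each pair as it arises. One of the tests must succeed, because otherwise a $K_h$-minor is produced.
\end{remark}

\section{Minor exclusion for directed networks}

\subsection{Embeddings into the line}

Call $f:V\to\mathbb R$ {\it nonexpanding} if $f(v)-f(u)\le\ell(uv)$ for every arc $uv$. The following theorem extends a result of Rabinovich \cite{Rab08} to digraphs. Its deduction from Theorem \ref{T:Main} follows the undirected argument.

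\begin{theorem}\label{T:Line}
Let $G$ be a strongly connected digraph with lengths that excludes $K_h$, and let $\mu$ be a probability measure on $V$. There is a nonexpanding $f$ with
\[
\sum_{x,y}\mu(x)\mu(y)\,|f(x)-f(y)|\ \ge\ \frac1{3072\,m}\sum_{x,y}\mu(x)\mu(y)\,d(x,y).
\]
\end{theorem}

\begin{proof}
Let $D=\sum_{x,y}\mu(x)\mu(y)d(x,y)$. We may assume $D>0$. Apply Theorem \ref{T:Main} with $\Delta=D/4$. In case (ii) take $f=d(A,\cdot)$. The pairs in $A\times B$ and $B\times A$ contribute at least $\frac{2}{256}\cdot\frac{D}{24m}=\frac D{3072m}$.

In case (i) let $K=B^+(z,\Delta)\cap B^-(z,\Delta)$. For all $x,y$ we have $d(x,y)\le d(x,K)+D/2+d(K,y)$. Hence one of the nonexpanding functions $f=-d(\cdot,K)$ and $f=d(K,\cdot)$ satisfies $\sum_x\mu(x)|f(x)|\ge D/4$. Since $f$ vanishes on $K$, the pairs in $V\times K$ contribute at least $D/6$.
\end{proof}

\subsection{The max-flow min-cut theorem}

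We also consider vertex capacities $c:V\to[0,\infty)$. Here $c(v)$ bounds the total flow on paths containing $v$, and the demand from $x$ to $x$ is carried by a one-vertex path. Let $\lambda_V$ be the maximum concurrent flow. As in \cite{FHL08}, put
\[
\varphi_V=\min\frac{c(S)}{\mu(A\cup S)\,\mu(B\cup S)},
\]
where the minimum is over partitions $V=A\cup S\cup B$ with no arc from $A$ to $B$ and with nonzero denominator. Parts may be empty. Every path from $A\cup S$ to $B\cup S$ meets $S$, so $\lambda_V\le\varphi_V$.

\begin{theorem}\label{T:Flow}
There is an absolute constant $C$ such that, for every digraph excluding $K_h$, all capacities and all product demands,
\[
\lambda\le\varphi\le C\log h\cdot\lambda\qquad\text{and}\qquad\lambda_V\le\varphi_V\le C\log h\cdot\lambda_V .
\]
Cuts satisfying the upper bounds can be found in polynomial time.
\end{theorem}

\begin{remark}
The order $\log h$ cannot be improved. For large $h$ take a bounded-degree expander with $n$ vertices, $h/2\le n<h$, and direct each edge both ways. It excludes $K_h$. With unit capacities and uniform demands, $\varphi$ and $\varphi_V$ are $\Omega(n)$. The average distance is $\Omega(\log n)$, so $\lambda$ and $\lambda_V$ are $O(n/\log n)$ \cite{LR99}.
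\end{remark}

\begin{proof}[Proof of Theorem \ref{T:Flow}]
If the support of $\mu$ is not contained in one strong component, then all four quantities vanish. Otherwise all flow paths lie in that component. A cut of the component extends to a cut of $G$ with the same ratio: put the other vertices that are reachable from the component on the source side, and all the rest on the sink side. So we may assume that $G$ is strongly connected.

Consider arc capacities. By linear programming duality there are lengths $\ell$ with
\[
\sum_{x,y}\mu(x)\mu(y)d(x,y)=1,\qquad\sum_{e\in E}c(e)\ell(e)=\lambda .
\]
Take $f$ from Theorem \ref{T:Line} and let $S_t=\{v:f(v)\le t\}$. Then
\begin{align*}
\lambda&\ge\sum_{uv\in E}c(uv)\big(f(v)-f(u)\big)_+=\int_{\mathbb R}c(S_t,V\smallsetminus S_t)\,dt\\
&\ge\varphi\int_{\mathbb R}\mu(S_t)\mu(V\smallsetminus S_t)\,dt
=\frac\varphi2\sum_{x,y}\mu(x)\mu(y)|f(x)-f(y)|\ge\frac{\varphi}{6144\,m}.
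\end{align*}

Now consider vertex capacities. Given weights $w:V\to[0,\infty)$, put $\ell(uv)=(w(u)+w(v))/2$. The least total weight of a path from $x$ to $y$ is $d(x,y)+(w(x)+w(y))/2$. Duality therefore gives weights with $\sum_vc(v)w(v)=\lambda_V$ and $D+W=1$, where
\[
D=\sum_{x,y}\mu(x)\mu(y)d(x,y),\qquad W=\sum_x\mu(x)w(x).
\]
Take $f$ from Theorem \ref{T:Line}, and assign to $v$ the closed interval of length $w(v)$ centered at $f(v)$. Let $A_t$, $S_t$ and $B_t$ consist of the vertices whose intervals lie below $t$, contain $t$, and lie above $t$, respectively. Since $f$ is nonexpanding, there is no arc from $A_t$ to $B_t$. Thus $\lambda_V=\int c(S_t)\,dt\ge\varphi_VJ$, where
\begin{align*}
J&=\int_{\mathbb R}\mu(A_t\cup S_t)\mu(B_t\cup S_t)\,dt\\
&=\sum_{x,y}\mu(x)\mu(y)\Big(f(y)-f(x)+\frac{w(x)+w(y)}2\Big)_+ .
\end{align*}
Dropping the weights shows that $J\ge D/(6144m)$. Dropping the positive part shows that $J\ge W$. Hence $1\le(6144m+1)J$ and $\varphi_V\le(6144m+1)\lambda_V$.

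Both computations remain valid if $\varphi$ and $\varphi_V$ are replaced by the least ratio among the $O(|V|)$ distinct cuts indexed by $t$. The last assertion now follows from Remark \ref{R:Alg}.
\end{proof}

\subsection{Directed tree-width}

\begin{definition}[\cite{JRST01}]
A set $C\subset V\smallsetminus X$ is {\it $X$-normal} if every directed walk in $G-X$ with both ends in $C$ stays in $C$. An {\it arboreal decomposition} consists of a rooted tree, a partition of $V$ into nonempty sets $W_a$ indexed by its nodes, and sets $X_e\subset V$ indexed by its edges, such that the union of the sets $W_a$ below any edge $e$ is $X_e$-normal. Its {\it width} is $\max_a|W_a\cup\bigcup_{e\ni a}X_e|-1$. The {\it directed tree-width} of $G$ is the least width of such a decomposition.
\end{definition}

For general digraphs an $O(\sqrt{\log n})$-approximation is given in \cite{KKK15}. For undirected minor excluded graphs, a constant-factor approximation of tree-width is given in \cite{FHL08}.

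\begin{theorem}\label{T:Dtw}
Given a digraph that excludes $K_h$ and has directed tree-width $k$, one can find an arboreal decomposition of width $O((k+1)\log h)$ in polynomial time.
\end{theorem}

\begin{proof}
A {\it haven of order $p$} assigns to each $Z\subset V$ with $|Z|<p$ a strong component $\beta(Z)$ of $G-Z$, so that $Z'\subset Z$ implies $\beta(Z)\subset\beta(Z')$. It is proved in \cite{JRST01} that a digraph with a haven of order $p$ has directed tree-width at least $p-1$. Hence for every $X\subset V$ there is a set $Z$ with $|Z|\le k+1$ such that no strong component of $G-Z$ contains more than half of $X$. Otherwise the components containing a majority of $X$ would form a haven of order $k+2$.

Let $q=240m(k+1)$. We first show how to find, for a given $X$, a set $S'$ with $|S'|\le q$ such that every strong component of $G-S'$ contains at most $\frac{15}{16}|X|$ vertices of $X$. If $|X|\le1$, take $S'=X$. Otherwise minimize $\sum_vw(v)$ over weights $w\ge0$ subject to
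\begin{equation}\label{E:LP}
\sum_{y\in X}\min\{1,\,d(x,y)+d(y,x)\}\ge|X|/2\qquad\text{for all }x\in X,
\end{equation}
where $\ell(uv)=w(u)+w(v)$. With the usual distance variables this is a linear program of polynomial size. The indicator function of $Z$ is feasible, so the optimum is at most $k+1$.

Apply Theorem \ref{T:Main} with $\mu$ uniform on $X$ and $\Delta=1/20$. In case (i), a vertex $x\in X\cap B^+(z,\Delta)\cap B^-(z,\Delta)$ would violate \eqref{E:LP}, because $\frac13+\frac23\cdot\frac15<\frac12$. So we obtain sets $A,B$ as in (ii). Every path from $A$ to $B$ has total weight greater than $1/(240m)$. Hence there are at most $q$ disjoint such paths, and by Menger's theorem a smallest set $S'$ meeting all of them has at most $q$ vertices. A strong component of $G-S'$ misses $A$ or $B$, as required.

The rest is the recursion of \cite{JRST01}. We process pairs $(C,X)$ in which $|X|\le16(q+1)$ and $C$ is a nonempty union of strong components of $G-X$, starting with $(V,\emptyset)$. Find $S'$ for $X$, and let $S$ be $S'$ together with one vertex of $C$. Create a node $a$ with $W_a=C\cap S$. For each strong component $C'$ of $G[C\smallsetminus S]$, let $K$ be the strong component of $G-S$ containing $C'$, and put $X'=S\cup(X\cap K)$. Then $|X'|\le(q+1)+15(q+1)$.

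The strong component of $G-X'$ containing $C'$ lies in $K$. It therefore avoids $X$, lies in $C\smallsetminus S$, and equals $C'$. In particular $C'$ is $X'$-normal. Process $(C',X')$, and attach the resulting tree to $a$ by an edge $e$ with $X_e=X'$. The set $W_a$ and the sets on all edges at $a$ are contained in $X\cup S$, so the width is less than $17(q+1)$. There are at most $|V|$ nodes, and the algorithm does not need to know $k$.
\end{proof}

\subsection{Digraphs without good random partitions}

Say that a digraph with lengths has a {\it random partition with loss $\beta$ at scale $\Delta$} if there is a random set $F$ of arcs such that $\Pr[e\in F]\le\beta\ell(e)/\Delta$ for every arc $e$, and $d_G(x,y)\le\Delta$ whenever $x$ and $y$ lie in the same strong component of $G-F$. The quasipartitions of \cite{KS21,MSS18,SSS19} satisfy a stronger condition, in which a path from $x$ to $y$ in $G-F$ already forces $d_G(x,y)\le\Delta$. For undirected graphs excluding $K_h$ the loss is bounded in terms of $h$ \cite{KPR93}. For digraphs this fails, although its consequence, Theorem \ref{T:Flow}, is true. The count in the proof below resembles the one in \cite{SSZ04}.

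\begin{example}\label{E:NoPart}
For every $N\ge3$ there is a digraph with lengths, whose underlying graph has tree-width at most $4$, in which every random partition at scale $N-2$ has loss at least $(N-2)/2$.
\end{example}

\begin{proof}
Let $G_0$ be one arc $st$ of length $1$. To form $G_{k+1}$, take $N$ copies of $G_k$ with terminals $s_i,t_i$ and two new terminals $s,t$. Add the arcs $ss_i$, $t_it$ and $t_is_{i+1}$ (indices modulo $N$), all of length $0$. The underlying graph of $G_k$ is contained in a graph obtained by gluing, along edges, cycles with two added universal vertices. So it has tree-width at most $4$. By induction, every path from $s$ to $t$ has length at least $1$, every unit arc lies on such a path of length exactly $1$, and every directed cycle has length at least $N$.

Consider a copy of $G_{k+1}$ inside $G=G_N$. A path from $s_1$ to $t_N$ that stays in this copy has length at least $N$. A path that leaves it contains a path from $t$ to $s$, which can be closed up by a path of length $1$. Hence $d_G(s_1,t_N)\ge N-1$.

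Almost surely $F$ contains no arc of length $0$. If each of the $N$ copies of $G_k$ in our copy kept a unit arc, then $s_1$ and $t_N$ would lie on a cycle of $G-F$. So one of them loses all of its unit arcs. By induction at most $(N-1)^N<N^N/2$ of the $N^N$ unit arcs of $G$ survive. Some unit arc thus belongs to $F$ with probability at least $1/2$.
\end{proof}

\section{Open problems}

The digraphs in Example \ref{E:NoPart} exclude $K_6$ but are not planar. This leaves the following question.

\begin{problem}
Do planar digraphs have random partitions with bounded loss at every scale, in the sense of strong components used above?
\end{problem}

The branch sets in Lemmas \ref{L:Minor} and \ref{L:Light} are connected only in the undirected sense, so our argument does not apply to directed notions of minor.

\begin{problem}
Is the flow-cut gap for product demands bounded on every class of digraphs that excludes a fixed digraph as a butterfly minor?
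\end{problem}

\end{document}
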